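# Positivity of the height of the Gross–Schoen cycle

Claude

*Autonomous unpublished manuscript*

## 1. Known results and new results

Let $K$ be a number field, or the function field of a curve over an algebraically closed field of any characteristic. Let $X/K$ be a smooth projective geometrically connected curve of genus $g\ge2$. After a finite extension, $X$ has split semistable reduction and a class $\xi$ with $(2g-2)\xi=\omega_X$. Put
$$h=\langle\Delta_\xi,\Delta_\xi\rangle,\qquad W=\frac{2g+1}{2g-2}\,\omega_a^2,\qquad \varphi=\sum_v\varphi(X_v)\log N(v),$$
where each complex embedding has weight $1$. The main theorem of Zhang's paper [Z] gives
$$h=W-\varphi,\qquad \langle\Delta_e,\Delta_e\rangle\ge h\quad\text{for every } e \text{ of degree } 1.\tag{1}$$
This writes $h$ as a difference of two nonnegative numbers and leaves its sign open. Conjecture 1.4.1 of [Z] (Grothendieck, Gillet–Soulé) predicts $h\ge0$.

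**Previous results.** These are the best results I know. The literature is cited from memory.

* Over function fields of characteristic $0$, Hodge theory gives $h\ge0$ [Z]. For hyperelliptic curves $h=0$.
* Cinkir [C] proved Zhang's conjectured lower bound for $\varphi(X_v)$ at finite places. Hence $h\le W$.
* Improving on de Jong [dJ], Wilms [W] proved $\omega_a^2\ge\frac{g-1}{2g+1}\varphi$, with better constants for $g\le4$. See [LSW] for function fields. This says $h\ge-W$.
* For $g\ge3$, Gao and Zhang [GZ] proved $h\ge\epsilon(g)h_{\rm Fal}-c(g)$, for normalized heights, on a dense open subset of $M_{g,\mathbb Q}$. This gives positivity for curves of large height in that subset.

The new results depend on one geometric invariant, the slope of the nef cone studied by Kouvidakis [K]:
$$s(X)=\max\{s:\ (g+s)(p_1^*\xi+p_2^*\xi)-s\Delta\ \text{ is nef on }X\times X\}.$$

**Theorem 1.** *There are absolute constants $c>0$ and $S$ such that, whenever $s(X)\ge S$,*
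$$c\Big(1-\frac{S}{s(X)}\Big)W\ \le\ \langle\Delta_\xi,\Delta_\xi\rangle\ \le\ W .$$
*Over function fields of any characteristic one may take $c=1/7$ and $S=18$.*

The lower bound is the new part. It proves the conjectured inequality $h\ge0$ for these curves, with no assumption on their height or reduction. For $s(X)>18$ it also strengthens the Hodge-theoretic bound over function fields of characteristic $0$.

**Corollary 2.** *Suppose $s(X)>S$. Over a number field,*
$$h\ge \tfrac c2\big(1-S/s(X)\big)(g-1)[K:\mathbb Q]>0.$$
*Over any field of characteristic $0$, all the cycles $\Delta_e$, and the Ceresa cycle based at $\xi$, have infinite order modulo rational equivalence.*

By Lemma 4 below, the condition $s(X)>S$ holds for:

* every smooth plane curve of large degree (degree $\ge39$ over function fields);
* every smooth complete intersection curve of large genus;
* every complex curve of large injectivity radius;
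* a dense open subset of $M_{g,\mathbb Q}$, for each large $g$.

For arbitrary curves I do not prove $h\ge0$, but I obtain the following.

**Theorem 3.** *For every $X$, with $s=s(X)$,*
$$\omega_a^2\ \ge\ \frac{(g-1)\big((s+2)g-3\big)}{sg(g+2)+5g^2-5g-3}\,\varphi .$$

The coefficient is strictly increasing in $s$ and equals Wilms's $\frac{g-1}{2g+1}$ at $s=1$. So it exceeds that constant for every non-hyperelliptic curve.

**Lemma 4.**

1. *One has $1\le s(X)\le\sqrt g$, and $s(X)>1$ if $X$ is not hyperelliptic.*
2. *If $X$ is birational to a projective curve of degree $d$, then $s(X)\ge g/(d-1)$.*
3. *The condition $s(X)>a$ is Zariski open in families.*
4. *If $X/\mathbb C$ has hyperbolic injectivity radius $r$, then $s(X)\ge2\sinh^2(r/4)$.*

*Proof.* (1) The class defining $s(X)$ has square $2g(g-s^2)$. For $s=1$ it is the pull-back of theta by the sum map, which is finite if $X$ is not hyperelliptic.

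(2) Let $u_i$ be the homogeneous coordinates. After division by the equation of $\Delta$, the sections $u_i(x)u_j(y)-u_j(x)u_i(y)$ have finitely many common zeros. So $d(p_1^*\xi+p_2^*\xi)-\Delta$ is nef.

(3) For $s\ge0$ the class is ample exactly when $s<s(X)$, and ampleness is open.

(4) By Hwang–To [HT], an irreducible curve $C\ne\Delta$ in $X\times X$ has area at least $8\pi\sinh^2(r/4)(C\cdot\Delta)$. Its area is $4\pi(g-1)\,C\cdot(p_1^*\xi+p_2^*\xi)$. ∎

A smooth plane curve therefore has $s\ge(d-2)/2$. A complete intersection with $\omega_X=\mathcal O(k)$ has $s>k/2$. In characteristic $0$, every genus $g$ occurs for a nodal plane curve of degree at most $\sqrt{2g}+3$. This justifies the list above.

**Method.** Wilms applies the Hodge index theorem to nef bundles on $X\times X$. We prove a cubic version for bundles that are positive only along one projection. The idea that such positivity suffices to produce sections comes from Vojta [V]. We apply it to a metric built from a truncated Green function.

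## 2. Notation

We use integrable adelic $\mathbb Q$-line bundles, written additively. Let $F$ be the pull-back of a class of degree $1$ on the base. On $Y=X\times X$, triple products are arithmetic intersection numbers, and $(L\cdot M)=LMF$ is the geometric one. A subscript $j$ denotes pull-back by $p_j$. A family of functions $f=(f_v)$ is identified with the trivial bundle with $-\log\|1\|_v=f_v$.

Metrize $\xi$ as $\omega_a/(2g-2)$, and let $\hat\Delta$ be the admissible diagonal. Set
$$\Theta=g\xi-\tfrac12\xi^2F,\qquad T=\Theta_1+\Theta_2,\qquad P=\xi_1+\xi_2-\hat\Delta-\xi^2F,\qquad\theta=\Theta^2 .$$
Then $\theta\ge0$ and $W=(4+2/g)\theta$. For integers $a,b$, the bundle
$$a^2\Theta_1+abP+b^2\Theta_2\tag{2}$$
is the pull-back of the canonically metrized symmetric theta class under $(x,y)\mapsto a(x-\xi)+b(y-\xi)$. It is therefore nef. We have
$$\begin{gathered}T^3=6g\theta,\qquad T^2P=0,\qquad TP^2=-4\theta,\qquad P^3=-h,\\ (T\cdot T)=2g^2,\qquad (T\cdot P)=0,\qquad (P\cdot P)=-2g.\end{gathered}\tag{3}$$
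The formula for $P^3$ is [Z, Theorem 2.3.5]. The other mixed products follow from admissible adjunction. Indeed, the Deligne pairings along either projection satisfy $\langle P,\xi_j\rangle=0$ and $\langle P,\hat\Delta\rangle=P|_\Delta=2\Theta$, so $\langle P,P\rangle=-2\Theta$.

The arithmetic volume $\widehat{\rm vol}$ is a birational invariant and does not decrease when an effective class is added. We use four standard facts about it on projective surfaces over $K$. They pass from models to adelic metrics by uniform approximation (see [YZ, §5.2]).

* **(V1)** For nef $M,N$, one has $\widehat{\rm vol}(M)=M^3$ and $\widehat{\rm vol}(M-N)\ge M^3-3M^2N$ (Siu; Yuan [Y1]).
* **(V2)** If $\widehat{\rm vol}(L)>0$, then on a birational modification $L=N+E$, with $N$ nef, $E$ effective and $N^3$ arbitrarily close to $\widehat{\rm vol}(L)$ (Fujita approximation [Ch, Y2, T]).
* **(V3)** For nef $N,H$, one has $N^3(H^3)^2\le(NH^2)^3$ (Khovanskii–Teissier; see [I] for number fields).
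* **(V4)** For $b\ge0$, one has $\widehat{\rm vol}(L+bF)\le\widehat{\rm vol}(L)+3b\,{\rm vol}(L_K)$ (see [M]).

## 3. A cubic Hodge index inequality

Call $L$ on $Y$ **$p_2$-positive** if $L+p_2^*A$ is nef for some nef $A$ on $X$. This property is preserved by sums and by adding any integrable bundle pulled back by $p_2$, including any multiple of $F$. By (2), $aT+bP$ is $p_2$-positive for all rational $a>0$ and $b$.

**Proposition 5.** *If $L$ is $p_2$-positive and $L_K$ is ample, then $\widehat{\rm vol}(L)\ge L^3$.*

*Proof.* Write $L=M-A_2$ with $M,A$ nef and $\deg A>0$. Choose $b$ so large that $b\deg A\ge A^2$ and $L+bF$ is big. For rational $t\in[0,1]$, the bundle $L_t=M+bF-tA_2$ is then big.

Take a decomposition $L_t=N+E$ as in (V2). Let $m\ge0$ be the degree of $E$ on the generic fibre of $p_2$. The projection formula gives
$$L_t^2A_2-N^2A_2=E(N+L_t)A_2=E(N+M)A_2+m(b\deg A-tA^2)\ge0 .$$
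By (V1), for rational $\eta>0$,
$$\widehat{\rm vol}(L_{t+\eta})\ge\widehat{\rm vol}(N-\eta A_2)\ge N^3-3\eta L_t^2A_2.$$
Hence $\widehat{\rm vol}(L_{t+\eta})\ge\widehat{\rm vol}(L_t)-3\eta L_t^2A_2$.

Sum this over a partition of $[0,1]$ and let the mesh tend to $0$. Since $L_0$ is nef,
$$\widehat{\rm vol}(L+bF)\ge L_0^3-3\int_0^1L_t^2A_2\,dt=(L+bF)^3=L^3+3b(L\cdot L).$$
Now apply (V4). Since $L_K$ is ample, ${\rm vol}(L_K)=(L\cdot L)$. ∎

**Proposition 6.** *Let $H$ be nef with $(H\cdot H)>0$, and let $(H\cdot D)=0$. If $H+D$ is $p_2$-positive and $(H+D)_K$ is ample, then*
$$3HD^2+D^3\le3\,\frac{(D\cdot D)}{(H\cdot H)}\,DH^2 .$$

*Proof.* By adding a small positive multiple of $F$ to $H$ and passing to the limit, we may assume $H^3>0$. Put $b=-DH^2/(H\cdot H)$ and $L=H+D+bF$, so that $LH^2=H^3$.

If $L=N+E$ as in (V2), then $NH^2\le H^3$, so $N^3\le H^3$ by (V3). Thus $\widehat{\rm vol}(L)\le H^3$, and Proposition 5 gives $L^3\le H^3$. Finally,
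$$L^3=H^3+3HD^2+D^3+3b(D\cdot D).\qquad∎$$

**Proof of Theorem 3.** The case $s(X)=1$ is Wilms's inequality. Otherwise take a rational $s$ with $1<s<s(X)$, and put
$$H=T+P,\qquad D_0=P+T/g,\qquad t=\frac{g(s-1)}{g-s}.$$
Then $H+tD_0$ is a positive multiple of $T+sP$. By (3), $(H\cdot D_0)=0$ and $(D_0\cdot D_0)/(H\cdot H)=-1/g$. Also
$$HD_0^2=-h-W,\qquad D_0^3=-h-\frac{12\theta}g+\frac{6\theta}{g^2},\qquad D_0H^2=-h-2\theta-\frac{4\theta}g .$$
Proposition 6 with $D=tD_0$ gives
$$3(h+W)+\frac{s-1}{g-s}\Big((g+3)h+\frac{3(3g+1)}{2g+1}W\Big)\ge0 .$$
Substitute $h=W-\varphi$ and let $s\to s(X)$. ∎

## 4. Truncating the Green function

Let $\mathbf G_v=-\log\|1_\Delta\|_v$ be the Green function of $\hat\Delta$. Define
$$f_v(x,y)=\min\{\mathbf G_v(x,y),\psi_v(y)\}.$$
At an archimedean place, $\psi_v$ is a smooth function, chosen in §6.

At a finite place, $\mathbf G_v=i_v+G_v$, where $i_v$ is the local intersection number and $G_v$ is the admissible Green function of the reduction graph [Z, §3.5]. There we take $\psi_v(y)=G_v(y,y)$. This function is integrable, being the difference between the model metric and the admissible metric on $\omega_X$. The maximum principle gives $G_v(x,y)\le G_v(y,y)$, and equality holds when $i_v(x,y)>0$. So $f_v=G_v$ at finite places.

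**Lemma 7.** *The bundle $\hat\Delta-f$ is $p_2$-positive.*

*Proof.* Up to a multiple of $F$ we have $\hat\Delta=T/g-P$. So $\hat\Delta+g\Theta_2$ is semipositive by (2). Choose a nef $A$ of degree $>2g-2$ such that $A-\psi-g\Theta$ is semipositive. Then $\hat\Delta-\psi_2+A_2$ is semipositive, and its underlying bundle is ample.

The Green function of $\hat\Delta-f$ is $\max(\mathbf G-\psi_2,0)$. So a local weight of $\hat\Delta-f+A_2$ is the maximum of two plurisubharmonic weights: that of $\hat\Delta-\psi_2+A_2$, and that of $A_2$ plus $\log|1_\Delta|$. The maximum is continuous and semipositive. At finite places, one sees this by approximating both semipositive metrics uniformly by Fubini–Study metrics, for which the maximum is again Fubini–Study.

A semipositive adelic metric on an ample bundle becomes nef after adding a multiple of $F$. ∎

For rational $0<\epsilon\le1$ and $1\le s<s(X)$, we have, up to a multiple of $F$,
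$$T+s(P-\epsilon f)=(1-s\epsilon/g)\,T+s(1+\epsilon)P+s\epsilon(\hat\Delta-f).$$
This bundle is $p_2$-positive, and its underlying bundle is ample.

Apply Proposition 6 with $H=T$ and $D=s(P-\epsilon f)$. We use (3), the bound $12\theta\le3W$, and the identity $fPT=0$, checked at each place below. The result is
$$h+\frac3sW\ \ge\ \sum_v\Gamma_v\log N(v),\tag{4}$$
where, in terms of local intersection numbers,
$$\Gamma_v=-3\epsilon\, f_v\Big(P^2+\frac{T^2}g\Big)+3\epsilon^2f_v^2\Big(P+\frac Ts\Big)-\epsilon^3f_v^3 .$$
By continuity, (4) also holds for $s=s(X)$. It remains to bound $\Gamma_v$ below by a fixed positive multiple of $\varphi_v=\varphi(X_v)$.

## 5. Finite places

Let $\ell$ be the total length of the reduction graph, $\mu$ its admissible measure and $K_v$ its canonical divisor. Write $G=G_v$ and
$$\tau=\int G(x,x)\,d\mu,\qquad \mathcal D=\int G(x,x)\big((2g-2)\,d\mu-\delta_{K_v}\big).$$
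Both are nonnegative, since $G(x,x)\ge0$ and $\mathcal D$ is the Dirichlet energy of $G(x,x)$. Lemmas 3.5.2–3.5.4 of [Z] and their proofs give
$$G\xi_i\xi_j=G\hat\Delta\xi_j=0,\qquad G\hat\Delta^2=-\varphi_v,\qquad G^2\xi_j=-\tau,\qquad G^2\hat\Delta=G^3-\mathcal D,$$
$$G^3=\frac{\ell+3\mathcal D}4-3\tau,\qquad \varphi_v=(2g+1)\tau+\frac{\mathcal D-\ell}4 .$$
Hence $GPT=GT^2=0$ and $GP^2=-\varphi_v$. Moreover
$$G^2P=\tau+\frac{\mathcal D-\ell}4,\qquad G^2T=-2g\tau\ge-\varphi_v-\frac\ell4 .$$
Since $\epsilon\le1$, the terms of $3\epsilon^2G^2P-\epsilon^3G^3$ involving $\tau$ and $\mathcal D$ have nonnegative sum. Thus
$$\Gamma_v\ge3\epsilon\varphi_v-(3\epsilon^2+\epsilon^3)\frac\ell4-\frac{3\epsilon^2}s\Big(\varphi_v+\frac\ell4\Big).$$
Cinkir's theorem [C] gives $\varphi_v\ge\frac{(g-1)^2}{2g(7g+5)}\ell$ for $g\ge4$. For $g\ge21$ it follows that $\ell\le16\varphi_v$, and so
$$\Gamma_v\ge\big(3\epsilon-12\epsilon^2-4\epsilon^3-15\epsilon^2/s\big)\varphi_v.\tag{5}$$

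**Proof of Theorem 1 for function fields.** Let $s=s(X)\ge18$, so that $g\ge324$. With $\epsilon=1/8$, the coefficient in (5) is at least $1/6$. By (1) and (4),
$$h+3W/s\ge(W-h)/6.$$
This is $h\ge\frac17(1-18/s)W$. ∎

## 6. Archimedean places

Fix a complex embedding and write $G=\mathbf G_v$. In this section $C$ denotes positive absolute constants, independent of $X$ and $g$.

Put $dd^c=\frac i\pi\partial\bar\partial$. Choose holomorphic forms with $i\int\omega_m\wedge\bar\omega_n=\delta_{mn}$, and set
$$\nu=g\mu=i\sum\omega_m\wedge\bar\omega_m,\qquad B(x,y)=\sum\omega_m(x)\overline{\omega_m(y)},$$
$$q(x,y)=\frac{|B(x,y)|^2}{B(x,x)B(y,y)},\qquad\beta=q\,\nu_1\nu_2 .$$
Then $0\le q\le1$ and $\int q(x,y)\,\nu(dy)=1$. Also $dd^c_xG=\mu-\delta_y$ and $\int G(x,y)\,\mu(dx)=0$.

The curvature of $T$ is $\nu_1+\nu_2$. The curvature of $P$ is
$$\Pi=i\sum\big(\omega_m(x)\wedge\bar\omega_m(y)+\omega_m(y)\wedge\bar\omega_m(x)\big).$$
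Its product with any $2$-form pulled back from a factor vanishes, so $f_vPT=0$. Off the diagonal, $dd^cG=\mu_1+\mu_2-\Pi$. By [Z, Proposition 2.5.3],
$$\Pi^2=-2\beta,\qquad\varphi_v=2\int G\beta .$$

Write $\mathcal D(u)=\frac1{2\pi}\int|\nabla u|^2$ and $\mathcal E(\lambda)=\iint G\,d\lambda\,d\bar\lambda\ge0$. If $\lambda$ has total mass $0$, Cauchy–Schwarz gives
$$\Big|\int\bar u\,d\lambda\Big|^2\le\mathcal D(u)\,\mathcal E(\lambda).\tag{6}$$

**Lemma 8.** $\varphi_v\ge(g-1)/2$.

*Proof.* Put $r_{mn}=i\omega_m\wedge\bar\omega_n/\nu-\delta_{mn}/g$. These functions have mean zero, and $\sum r_{mn}(x)\overline{r_{mn}(y)}=q(x,y)-1/g$. Thus
$$\sum\mathcal E(r_{mn}\nu)=\varphi_v/2,\qquad \sum\int|r_{mn}|^2\nu=g-1.$$
On the diagonal $q=1$ and $d_xq=0$. Hence
$$\sum\mathcal D(r_{mn})=-\int (dd^c_x\log q)|_{y=x}=\int dd^c\log B(x,x)=4(g-1).$$
Now (6) and Cauchy–Schwarz give $(g-1)^2\le2(g-1)\varphi_v$. ∎

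### 6.1. The choice of $\psi$

We first flatten the thin parts of the hyperbolic metric. By the collar lemma, the short closed geodesics have disjoint collars of bounded area. On the collar of a geodesic of length $l$, the metric is
$$\rho(t)^2(dt^2+d\vartheta^2),\qquad \rho(t)=\frac{l}{2\pi\cos(lt/2\pi)},\qquad\vartheta\in\mathbb R/2\pi\mathbb Z.$$
Here $\rho\ge1/\pi$ at the ends, $|(\log\rho)'|\le\rho$, and $(\log\rho)''=\rho^2$.

Compose $\log\rho$ with a fixed smooth convex nondecreasing function that is the identity for $\rho\ge1/10$ and constant for $\rho\le1/20$. This gives a conformal metric, with area form $\sigma$ and distance $d$, having the following properties.

* **(B1)** Every point is the centre of a holomorphic chart onto the unit disc in which the logarithm of the density of $\sigma$ has $C^2$-norm at most $C$.
* **(B2)** The Chern form $\kappa$ of $\omega_X$ for this metric is nonnegative.
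* **(B3)** There are disjoint flat cylinders $Z=[0,L_Z]\times\mathbb R/2\pi\mathbb Z$, with $L_Z\ge1$, on which the metric is a fixed multiple of $dt^2+d\vartheta^2$. Every point of their complement $X_0$ is within distance $C$ of a ball of radius $1/C$ on which the metric is hyperbolic.

By (B1) and the mean value inequality, the density $n=\nu/\sigma$ is at most $C$.

**Lemma 9.** *There is a smooth $C$-Lipschitz function $\psi\ge1$ such that:*

* (a) $dd^c\psi=\kappa-(2g-2)\mu$;
* (b) $|\nabla_xG(x,y)|\le C(1+1/d(x,y))$;
* (c) $\psi(y)-C-C\,d(x,y)\le G(x,y)\le\psi(y)+\log^+(1/d(x,y))$;
* (d) *the function $w(x,y)=(G(x,y)-\psi(y))_+$ satisfies $\int w(x,y)\,\nu(dx)\le1/16$ for all $y$.*

*Proof.* Take a chart $z$ as in (B1) and a point $x$ with $|z(x)|\le1/2$. Let $\chi$ be a fixed cutoff, equal to $1$ on $|z|\le3/4$ and supported in $|z|\le7/8$. The function
$$u(y)=\frac{\partial G(x,y)}{\partial z(x)}-\frac{\chi(y)}{2(z(y)-z(x))}$$
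is smooth on $X$. The form $dd^cu$ is bounded by $C$, is supported in $|z|\le7/8$, and has integral $0$.

Integration by parts and the Poincaré inequality on the disc give $\mathcal D(u)\le C\mathcal D(u)^{1/2}$. So $\mathcal D(u)\le C$, and interior elliptic estimates bound the oscillation of $u$ on $|z|\le9/10$. The maximum principle extends this bound to $X$. Finally $|\int u\,\mu|\le C$, because $G$ has mean zero and $n\le C$. Hence $|u|\le C$.

This proves (b). By symmetry it also shows that $G(x,y)+\log|z(x)-z(y)|$ is $C$-Lipschitz where $|z(x)|,|z(y)|\le1/2$. Therefore
$$\psi_0(y)=\lim_{x\to y}\big(G(x,y)+\log d(x,y)\big)$$
is $C$-Lipschitz, and $|G+\log d-\psi_0(y)|\le C$ when $d\le1/C$. The function $\psi_0$ is the logarithm of the ratio of the Arakelov metric to our metric on $\omega_X$, so it satisfies (a).

The function $G(\cdot,y)$ is subharmonic off $y$. The maximum principle and (b) give
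$$\psi_0(y)-C-Cd\le G\le\psi_0(y)+C+\log^+(1/d).$$
Integrating against $\mu$ shows $\psi_0\ge-C$. Take $\psi=\psi_0+C_0$ with $C_0$ a large absolute constant. Then $w\le\log^+(r/d)$ with $r=e^{C-C_0}$, and (d) follows from $n\le C$. ∎

Put $\Lambda=\int\psi\,\nu\ge g$. Integrating (a) against $\psi$ gives
$$\mathcal D(\psi)+\int\psi\,\kappa\le2\Lambda.\tag{7}$$

### 6.2. An archimedean analogue of Cinkir's inequality

**Proposition 10.** *There are absolute constants $g_0$ and $C_1\ge1$ such that $\Lambda\le C_1\varphi_v$ whenever $g\ge g_0$.*

*Proof.* Put $I=\int G_+\,\beta$.

**Step 1: the cylinders.** Let $\psi_Z=\max_Z\psi$. Let $\bar\psi(t)$ be the average of $\psi$ on the circle with coordinate $t$, and put $b_Z=\bar\psi(0)+\bar\psi(L_Z)$. Since $\psi\ge1$ is Lipschitz, its values at points a bounded distance apart are comparable. So (B1)–(B3), Fubini and (7) give
$$\int_{X_0}\psi\,\sigma+\sum_Zb_Z\le C\int\psi\,\kappa\le C\Lambda.\tag{8}$$

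Fix $Z$, and write $L=L_Z$ and $\delta(t)=\min(t,L-t)$. Expand holomorphic forms as $\sum_k a_ke^{k\zeta}d\zeta$, where $\zeta=t+i\vartheta$. The modes are orthogonal on each circle. Each mode contributes at most $1$ to $\nu(Z)$, because the orthonormal basis can be chosen so that only one member has $a_k\ne0$. Together with $n\le C$, this shows that the push-forward of $\nu|_Z$ to $[0,L]$ is
$$\big(m_Z/L+r_Z(t)\big)\,dt,\qquad 0\le m_Z\le1,\qquad0\le r_Z\le Ce^{-2\delta}.\tag{9}$$
Here $m_Z$ is the mass of the mode $k=0$.

By Lemma 9(a), $-\bar\psi''=(2-2/g)(m_Z/L+r_Z)$. So $\bar\psi$ is positive and concave. It follows that $\psi\ge\psi_Z/C$ on the middle third of $Z$, and that
$$m_Z\psi_Z\le C\int_Z\psi\,\nu,\qquad\psi_Z\le C(b_Z+m_ZL).$$

Apply (6) to $\delta$, extended by zero, and to the difference of the uniform probability measures on the middle circle and on an end circle. By Lemma 9(c), this difference has energy at most $C\psi_Z$. We obtain $L^2\le CL\psi_Z$, that is,
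$$L_Z\le C\psi_Z.\tag{10}$$
Combining the last three inequalities gives $\psi_Z\le C(b_Z+\int_Z\psi\nu)$. With (8) and (10),
$$\sum_Z\psi_Z\le C\Lambda,\qquad\sigma(X)\le C\Lambda.\tag{11}$$

**Step 2: $\Lambda\le C(I+g)$.** Let $X_R$ be the union of $X_0$ and the parts $\delta\le R$ of the cylinders. By (9),
$$\Lambda\le\int_{X_R}\psi n\,\sigma+C\sum m_Z\psi_Z+Ce^{-2R}\sum\psi_Z .$$
By (11), we can fix an absolute $R$ for which the last term is at most $\Lambda/2$. Then $\int_{X_R}\psi\,\sigma\le C\Lambda$ by (8) and (11). Applying Cauchy–Schwarz to the first two terms gives
$$\Lambda\le C\Big(\int_X\psi n^2\sigma+\sum m_Z^2\psi_Z\Big).\tag{12}$$

The mean value inequality for $B(\cdot,y)$ gives $\int_{d(x,y)<1}q(x,y)\,\nu(dx)\ge n(y)/C$. On this region $\psi(y)\le G_++C$. So the first term of (12) is at most $C(I+g)$.

For the second term, let $Q\subset Z$ be the central subcylinder of length $\eta L_Z$. For a small absolute $\eta>0$, Lemma 9(c) and (10) give $\psi_Z\le C(G_++1)$ on $Q\times Q$.

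The number $\beta(Q\times Q)$ is the squared Hilbert–Schmidt norm of the matrix $(i\int_Q\omega_m\wedge\bar\omega_n)$. This matrix has an eigenvalue at least $\eta m_Z$, as one sees from the unit form maximizing $|a_0|$. Hence
$$m_Z^2\psi_Z\le C\int_{Q\times Q}(G_++1)\,\beta .$$
Summing over $Z$ completes Step 2.

**Step 3: $I\le3\varphi_v+C\Lambda/g$.** The closed form $\Omega=\nu_1+\nu_2-\Pi$ satisfies $\Omega\ge(1-q)\nu_2\ge0$, by inspection of its $2\times2$ matrix. Off the diagonal,
$$dd^cG\wedge\Omega=2(g\mu_1\mu_2-\beta),$$
and this form has total mass $0$. For smooth nondecreasing $\chi$ that is constant near $+\infty$, Stokes' theorem gives
$$0\le\int\chi'(G)\,dG\wedge d^cG\wedge\Omega=2\int\chi(G)(\beta-g\mu_1\mu_2).$$
Letting $\chi$ tend to $\min(t,0)$, and then to $t$, we obtain
$$\int G_-\,\beta\le g\int|G|\,\mu_1\mu_2,\qquad \frac1{2\pi}\iint(1-q)|\nabla_xG|^2\,\sigma(dx)\,\nu(dy)\le\varphi_v.\tag{13}$$

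For $y\ne y'$ we have $G(y,y')=\frac1{2\pi}\int\langle\nabla_xG(x,y),\nabla_xG(x,y')\rangle\,\sigma(dx)$. Therefore
$$\int|G|\,\mu_1\mu_2\le\frac1{2\pi}\int\Big(\int|\nabla_xG|\,\mu(dy)\Big)^2\sigma(dx).$$
Split the inner integral using $1=(1-q)+q$. The square of the first part is at most $\frac1g\int(1-q)|\nabla_xG|^2\nu(dy)$. The second part is at most $C/g$, by Lemma 9(b), $\int q\,\nu(dy)=1$ and $n\le C$. So (11) and (13) give
$$g\int|G|\,\mu_1\mu_2\le2\varphi_v+C\Lambda/g .$$
Since $I=\varphi_v/2+\int G_-\beta$, Step 3 follows.

Steps 2 and 3 and Lemma 8 give $\Lambda\le C\varphi_v+C\Lambda/g$. For large $g$ the last term is absorbed into the left side. ∎

### 6.3. The local gain

**Lemma 11.** *With $\psi_v=\psi$, one has $\Gamma_v\ge\frac32\epsilon\varphi_v-20\epsilon^2\Lambda$.*

*Proof.* Put $u=G-\psi_2$ and $f'=\min(u,0)$, so that $f=f'+\psi_2=G-w$. Put $\eta=dd^c\psi_2$ and $\alpha=\mu_1+\mu_2-\Pi-\eta$. Off the diagonal, $dd^cu=\alpha$. For any smoothly metrized $M$,
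$$f'^2M=\int f'\,\alpha\wedge c_1(M),\qquad f'^3=\int f'\,\alpha^2.\tag{14}$$

To prove (14), replace $\min(t,0)$ by a smooth concave $\chi$ that agrees with it outside a small interval. Stokes' theorem gives the two formulas with $\chi_2(u)$ and $\chi_3(u)$, respectively, as integrands, where $\chi_j(t)=-\int_t^\infty(\chi')^j$. As the interval shrinks, $\chi$ and $\chi_j$ tend uniformly to $\min(t,0)$. The intersection numbers converge because the regularized maxima in Lemma 7 remain semipositive.

Set
$$w_\beta=\int w\beta,\qquad w_\mu=g\int w\,\mu_1\mu_2,\qquad w_\eta=\int w\,\nu_1\wedge\eta.$$
Lemmas 8 and 9 give $w_\beta\le g/16\le\varphi_v/4$, $\ 0\le w_\mu\le1/16$ and $|w_\eta|\le g/4$. Expanding with (14), and using (7) and $\Lambda\ge g$, we find
$$\begin{aligned}
-f(P^2+T^2/g)&=\varphi_v-2w_\beta+2w_\mu\ \ge\ \varphi_v/2,\\
f^2P&=2\int f'\beta=\varphi_v-2w_\beta-2\Lambda\ \ge\ -2\Lambda,\\
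f^2T&=-2\Lambda-2w_\mu-w_\eta\ \ge\ -3\Lambda,\\
f^3&=\int f'\,(2\mu_1\mu_2-2\beta+\mu_1\wedge\eta)\ \le\ 2\Lambda+\mathcal D(\psi)-w_\eta/g\ \le\ 5\Lambda .
\end{aligned}$$
Insert these in the definition of $\Gamma_v$ and use $\epsilon\le1\le s$. ∎

## 7. End of the proofs

**Proof of Theorem 1 for number fields.** Fix a rational $\epsilon$ with $0<\epsilon\le1/(40C_1)$. Put
$$S=\max(3/\epsilon,\sqrt{g_0}),\qquad c=\frac{\epsilon}{1+\epsilon}.$$
If $s=s(X)\ge S$, then $g\ge S^2\ge\max(g_0,21)$. At finite places, (5) gives $\Gamma_v\ge\epsilon\varphi_v$. At archimedean places, Proposition 10 and Lemma 11 give the same bound. By (1) and (4),
$$h+3W/s\ge\epsilon(W-h).$$
Hence $h\ge c(1-S/s)W$. The upper bound $h\le W$ follows from $\varphi\ge0$. ∎

**Proof of Corollary 2.** Over a number field, Theorem 1 gives $h\ge0$. So $W\ge\varphi\ge[K:\mathbb Q](g-1)/2$ by Lemma 8, and Theorem 1 gives the stated bound. By (1), every $\Delta_e$ then has positive height, and so has infinite order.

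Over an arbitrary field of characteristic $0$, suppose that a nonzero multiple of $\Delta_e$ is rationally trivial. Spread out $X$, $e$ and the rational equivalence over a variety over $\overline{\mathbb Q}$. By Lemma 4(3), a general closed fibre still has $s>S$, which contradicts the number field case. The statement about the Ceresa cycle follows from [Z, Theorem 1.5.5]. ∎
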